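\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Ag}[1]{\langle#1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
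\DeclareMathOperator{\dv}{div}

\begin{document}

\title[]{Quantum ergodicity of Dirichlet eigenfunctions in periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the operators $-\dv(A(\cdot/\e)\nabla)$ with periodic coefficients, we determine the distribution of the Dirichlet eigenfunctions with eigenvalues up to a small constant multiple of $\e^{-2}$. In any smooth strictly convex domain and for generic $A$, all but a vanishing proportion of them are equidistributed, in space and in phase space. This includes balls and ellipsoids, where the homogenized problem is integrable. The cause is the boundary layer. It is a first-order correction at fixed frequency, but it diffracts waves of frequency $1/\e$ into a dense set of directions.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

We study the high-frequency Dirichlet eigenfunctions of the scalar operator
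\[
\cL_\e=-\dv(A(x/\e)\nabla)
\]
in a bounded domain $\Omega\subset\R^d$, $d\ge2$. Fix $\Lambda>1$, and let $\cC_\Lambda$ be the set of real $d\times d$ matrix functions $A$ with the following properties:
\begin{itemize}
\item Symmetry: $A^T=A$.
\item Ellipticity: the eigenvalues of $A(y)$ lie in $(\Lambda^{-1},\Lambda)$.
\item Periodicity: $A$ is invariant under translations by $\Z^d$.
\item Regularity: $A$ is of class $C^\infty$.
\end{itemize}
With the $C^\infty$ topology, $\cC_\Lambda$ is a Baire space. The domain will always be smooth and strictly convex, in the sense that its principal curvatures are positive. Let $\lambda_{\e,j}$ be the Dirichlet eigenvalues of $\cL_\e$ and $\phi_{\e,j}$ any orthonormal basis of corresponding eigenfunctions. The index $\e=0$ refers to the homogenized operator $\cL_0=-\dv(\widehat A\nabla)$.

For fixed $j$ the picture is well understood. Convergence of the eigenpairs goes back to Kesavan \cite{Ke}, and the first-order correction of the eigenvalues was studied in \cite{SV,MV,Pr}. Building on the theory of boundary layers \cite{GM,AKMP,SZ}, Zhuge \cite{Zh} proved for $d\ge3$ that, if $\lambda_{0,j}$ is simple,
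\begin{equation}\label{zhuge}
\phi_{\e,j}=\phi_{0,j}+\e\chi(x/\e)\nabla\phi_{0,j}+\e\Psi^{bl}\phi_{0,j}+O(\e^{\frac32-})\quad\text{in }L^2(\Omega).
\end{equation}
Here $\chi$ is the corrector and $\Psi^{bl}$ accounts for the boundary layer.

There are, however, about $\e^{-d}$ eigenfunctions whose wavelength exceeds the period. Their eigenvalues are controlled by the estimate of Kenig, Lin and Shen \cite{KLS},
\begin{equation}\label{kls}
|\lambda_{\e,j}-\lambda_{0,j}|\le C\e\lambda_{0,j}^{3/2},
\end{equation}
and the limit set of the numbers $\e^2\lambda_{\e,j}$ was studied by Allaire and Conca \cite{AC}. For the eigenfunctions there are bounds on the boundary flux \cite{KLS,LS} and a detailed description in dimension one \cite{CZ}. To our knowledge it was not known, for $d\ge2$, where these eigenfunctions are located, or whether they continue to resemble those of $\cL_0$.

Our main result answers this question for generic coefficients. Put
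\[
I_\e(\mu)=\{j:\lambda_{\e,j}<\mu\e^{-2}\}.
\]

\begin{theorem}\label{thm1}
There is $\mu_0=\mu_0(d,\Lambda)>0$ with the following property. For every bounded, smooth and strictly convex domain $\Omega$ there is a residual set $\mathcal G\subset\cC_\Lambda$ such that, if $A\in\mathcal G$, $0<\mu\le\mu_0$ and $F\in C(\overline\Omega)$, then
\begin{equation}\label{qe}
\lim_{\e\to0}\frac1{\#I_\e(\mu)}\sum_{j\in I_\e(\mu)}\bigg|\int_\Omega F|\phi_{\e,j}|^2-\frac1{|\Omega|}\int_\Omega F\bigg|^2=0 .
\end{equation}
\end{theorem}

No dynamical assumption is made on $\Omega$. Some condition on $A$ is necessary. If $A=I$ and $\Omega$ is the unit ball, a positive proportion of the separated eigenfunctions have angular momentum at least half their frequency. These are exponentially small in $\{|x|<1/4\}$, so (\ref{qe}) fails. More generally, for every $A$, the billiard flow of $\cL_0$ in a ball is that of an ellipsoid, which is completely integrable.

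Equidistribution also holds at the scale of the period and in momentum. Let $E(k)$ be the first Bloch eigenvalue of $-\dv(A\nabla)$, and $e^{ik\cdot x}p_k(x)$ the normalized Bloch wave. Put $K=\{E<\mu_0\}$ and $Z=\Omega\times K$. For a function $a$ on $Z$, let $\bar a(\mu)$ be its mean over $\Omega\times\{E=\mu\}$ with respect to $dx\,dS(k)/|\nabla E|$. For $F\in C(\overline\Omega\times\T^d)$, let
\[
a_F(x,k)=\int_{\T^d}F(x,\theta)|p_k(\theta)|^2\,d\theta .
\]
The quantization $\Op(a)$ is recalled in Section 2. It acts on the rescaled eigenfunctions $\varphi_j(x)=\e^{d/2}\phi_{\e,j}(\e x)$.

\begin{theorem}\label{thm2}
Let $\Omega$ and $A\in\mathcal G$ be as in Theorem \ref{thm1}. Suppose that either $a\in C_c^\infty(Z)$ and $B=\Op(a)$, or $a=a_F$ and $B$ is multiplication by $F(\e x,x)$. Then
\[
\lim_{\e\to0}\e^d\sum_{j\in I_\e(\mu_0)}\big|\Ag{B\varphi_j,\varphi_j}-\bar a(\e^2\lambda_{\e,j})\big|^2=0 .
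\]
\end{theorem}

The effect is already present in a range where the eigenvalues do homogenize.

\begin{corollary}\label{cor}
For $A\in\mathcal G$ there are $\mu_\e\to0$ such that (\ref{qe}) holds with $\mu=\mu_\e$ for all $F\in C(\overline\Omega)$, while $\lambda_{\e,j}/\lambda_{0,j}\to1$ uniformly for $j\in I_\e(\mu_\e)$.
\end{corollary}

Property (\ref{qe}) is known as quantum ergodicity. For a fixed operator it follows from ergodicity of the classical flow, by the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Sh,Ze,CdV}; see \cite{GL,ZZ} for billiards. That hypothesis fails in every smooth strictly convex planar domain \cite{La}. The work closest to ours is that of Jakobson, Safarov and Strohmaier \cite{JSS}, who treat rays that split at the interface of a discontinuous metric. They assume that the resulting Markov process is ergodic and that split rays do not recombine. Here each ray splits into infinitely many, through a quasiperiodic boundary layer, and we prove both properties. Quantum ergodicity on periodic graphs with periodic boundary conditions is studied in \cite{MS}; the mechanism there is different.

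\begin{remark}
We do not obtain a rate, and we do not exhibit a particular element of $\mathcal G$. We also do not locate the frequency at which (\ref{zhuge}) gives way to (\ref{qe}).
\end{remark}

The paper is organized as follows. Section 2 collects facts about Bloch waves. In Section 3 we solve the scattering problem in a half-space with normal $n$. A wave with tangential momentum $\xi$ is reflected into the waves with tangential momenta $\xi+2\pi g^\top$, $g\in\Z^d$, where $g^\top$ is the projection of $g$ onto $n^\perp$. For almost every $n$ these momenta are dense. The amplitudes are boundary values of holomorphic functions of the energy, defined by the lifted problem of G\'erard-Varet and Masmoudi \cite{GM}. In Section 4 we show that, for generic $A$, they are almost everywhere nonzero and rays do not recombine. Continuation to negative energy avoids all small divisors. Section 5 describes the limit of the evolution in $\Omega$, and Section 6 completes the proofs by comparing forward and backward time averages, as in Hopf's argument for geodesic flows.

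\section{Notations and Preliminaries}

We put $L=1/\e$ and $H=-\dv(A\nabla)$ on $L^2(\R^d)$. Let $H_L$ be the Dirichlet realization of $H$ in $L\Omega$. Its eigenpairs are $(\e^2\lambda_{\e,j},\varphi_j)$. Functions on subdomains are extended by zero. Inner products are linear in the first slot, and $|u\rangle\langle w|$ is the operator $f\mapsto\Ag{f,w}u$. Given a unit vector $n$, we write $k^\top=k-(k\cdot n)n$.

\subsection*{Bloch waves}
The following facts come from analytic perturbation theory at $k=0$; see \cite{CV,Ku}. The constants $r_0,r_1,\mu_0,\mu_1$ depend only on $d$ and $\Lambda$.

For $k\in\C^d$ with $|k|\le r_0$, the operator $-(\nabla+ik)\cdot A(\nabla+ik)$ on $\T^d$ has a simple eigenvalue
\[
E(k)=E(-k)=\widehat Ak\cdot k+O(|k|^3)
\]
with eigenfunction $p_k$. Both are analytic in $(A,k)$. We normalize so that $\int p_kp_{-k}=1$, and $p_{-k}=\overline{p_k}$ for real $k$. On the real ball $E$ has positive definite Hessian. We write $v=\nabla E$ and $\psi_k=e^{ik\cdot x}p_k$.

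Let $\xi\in n^\perp$, $|\xi|\le r_1$ and $|z|\le\mu_1$. By Rouch\'e's theorem the equation $E(\xi+\kappa n)=z$ has exactly two roots with $|\kappa|\le r_0/2$. For $z\notin[0,\infty)$ we label them $\kappa_\pm(\xi,z)$, with $\pm\operatorname{Im}\kappa_\pm>0$. They continue holomorphically from above across real $z>\min_\kappa E(\xi+\kappa n)$, and there $\pm n\cdot v(\xi+\kappa_\pm n)>0$.

Fix $\mu_0<\mu_1$ so small that $K=\{E<\mu_0\}$ lies in $\{|k|<r_1\}$ and $2\mu_0$ is below the second band. For $y\in\R^d$ let
\[
J_y\alpha(x)=(2\pi)^{-d/2}\int_K\alpha(k)e^{ik\cdot(x-y)}p_k(x)\,dk,\qquad J=J_0 .
\]
This is an isometry of $L^2(K)$ onto the spectral subspace of $H$ for $[0,\mu_0)$, and $HJ_y=J_yE$. If $\alpha\in C_c^\infty(K)$, integration by parts in $k$ gives, for every $N$,
\begin{equation}\label{nsp}
\begin{gathered}
|J_y(e^{-itE}\alpha)(x)|\le C_N(1+|x-y|+|t|)^{-N}\\
\text{whenever }\dist(x-y,\,t\,v(\supp\alpha))\ge c(|x-y|+|t|).
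\end{gathered}
\end{equation}
The same bound holds for the gradient, and for the kernel of $Je^{-itE}\alpha J^*$ at $(x,y)$.

\subsection*{Rays}
Give $Z$ the measure $dm=(2\pi)^{-d}dx\,dk$. The ray through $(x,k)$ is $\Phi_t(x,k)=(x+tv(k),k)$. Let $K_\pm(n)=\{k\in K:\pm n\cdot v(k)>0\}$. The map $k\mapsto(\xi,\mu)=(k^\top,E(k))$ is a diffeomorphism of each of $K_\pm(n)$ onto the same open set $D(n)$, with Jacobian $|n\cdot v|$. The slices of $D(n)$ at fixed $\mu$ are convex.

Let $n(y)$ be the inner normal at $y\in\partial\Omega$, and put
\[
\Sigma=\{(y,\xi,\mu):y\in\partial\Omega,\ (\xi,\mu)\in D(n(y))\},\qquad d\varsigma=(2\pi)^{-d}d\sigma(y)\,d\xi\,d\mu .
\]
A point of $\Sigma$ labels one incoming ray ending at $y$ and one outgoing ray starting at $y$. Up to a null set, $Z$ is parametrized by $(y+sv(k),k)$ with $k\in K_\pm(n(y))$ and $\pm s>0$, for either choice of sign. In these coordinates $dm=d\varsigma\,ds$. In particular, the map from the initial to the final label of a chord preserves $\varsigma$. So do the shifts
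\[
\vartheta_g(y,\xi,\mu)=(y,\xi+2\pi g^\top,\mu),\qquad g\in\Z^d .
\]

A \emph{broken trajectory} follows rays, with finitely many reflections. When it reaches the boundary with label $\rho$, it leaves with any label $\vartheta_g\rho\in\Sigma$. Let $C_t\subset Z$ be the set of points whose ray reaches the boundary before time $t$, so that $m(C_t)\le Ct$. Let $\Phi_{g,t}$ be the time-$t$ map along trajectories with exactly one reflection, of order $g$. It is defined on a subset $Z_{g,t}$ of $C_t$, and it is injective and measure preserving.

We call $n$ \emph{irrational} if $g\cdot n\ne0$ for all $g\in\Z^d\setminus\{0\}$. Then the vectors $g^\top$ are distinct and dense in $n^\perp$. Almost every boundary point has an irrational normal.

\subsection*{Quantization}
For $a\in C_c^\infty(Z)$ put $\Op(a)=Ja^wJ^*$, where $a^w$ is the operator on $L^2(K)$ with kernel
\[
\Big(\frac L{2\pi}\Big)^d\int e^{-iLx\cdot(k-k')}a\Big(x,\frac{k+k'}2\Big)\,dx .
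\]

\begin{proposition}\label{calc}
Let $a,b\in C_c^\infty(Z)$ and $h\in C_c^\infty(\R)$. As $L\to\infty$ the following hold, with errors between operators measured in norm.

(i) $\Op(a)^*=\Op(\overline a)$, $\Op(a)\Op(b)=\Op(ab)+o(1)$, and $L^{-d}\tr\Op(a)\to\int a\,dm$.

(ii) $\Op(a)F(x/L,x)\Op(b)=\Op(a\,a_Fb)+o(1)$ for smooth $F$.

(iii) $h(H_L)\Op(a)=\Op(h(E)a)+o(1)$. If the rays from $\supp a$ stay in $\Omega$ up to time $t$, then $e^{-itLH_L}\Op(a)e^{itLH_L}=\Op(a\circ\Phi_t^{-1})+o(1)$.

(iv) $L^{-d}\#I_\e(\mu)\to m(\Omega\times\{E<\mu\})$ for $\mu\le\mu_0$.
\end{proposition}

With $H$ in place of $H_L$, (i)--(iii) are the usual semiclassical calculus; see \cite{GMMP,Zw}. One passes to $H_L$ by Duhamel's formula, since $\Op(a)$ and its free evolution are $O(L^{-\infty})$ near $\partial(L\Omega)$. Part (iv) is the existence of the integrated density of states \cite{Shu}.

The next lemma resolves $\Op(a)$ into wave packets that focus on the boundary.

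\begin{lemma}\label{frame}
Fix a sign, and let $\alpha(y,s,k)$ be smooth with compact support in
\[
\{y\in\partial\Omega,\ k\in K_\pm(n(y)),\ \pm s>0,\ y+sv(k)\in\Omega\}.
\]
Put $u_{y,s}[\alpha]=J_{Ly}(e^{-iLsE}\alpha(y,s,\cdot))$. Then
\[
L^d\iint\big|u_{y,s}[\alpha]\big\rangle\big\langle u_{y,s}[\alpha]\big|\,d\sigma(y)\,ds=\Op(a)+O(L^{-1}),
\]
where $a(y+sv(k),k)=(2\pi)^d|\alpha(y,s,k)|^2/|n(y)\cdot v(k)|$.
\end{lemma}

\begin{proof}
In the variable $k$ the operator has the kernel
\[
L^d\iint e^{-iL[y\cdot(k-k')+s(E(k)-E(k'))]}\alpha(y,s,k)\overline{\alpha(y,s,k')}\,d\sigma\,ds .
\]
The phase is stationary in $(y,s)$ only if $k^\top=k'^\top$ and $E(k)=E(k')$, that is, if $k=k'$. We may therefore restrict to a neighborhood of the diagonal. There $E(k)-E(k')=(k-k')\cdot w(k,k')$ with $w(k,k)=v(k)$. The substitution $x=y+sw$, whose Jacobian is $|n\cdot w|$, exhibits a pseudodifferential operator with principal symbol $a$.
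\end{proof}

\section{Boundary Layers in a Half-Space}

Fix a unit vector $n$. For $y\in\R^d$ put $r=(x-y)\cdot n$, and let $H_y$ be the Dirichlet realization of $H$ in $\{r>0\}$. From now on $\chi=\chi(r)$ denotes a smooth cutoff, equal to $0$ for $r\le1/2$ and to $1$ for $r\ge1$.

For $\alpha\in C_c^\infty(K_\pm)$, the $L^2$ norm of $[H,\chi]J_ye^{-itE}\alpha$ decays rapidly as $|t|\to\infty$, by (\ref{nsp}). Hence the limits
\[
W_\pm(y)\alpha=\lim_{t\to\pm\infty}e^{itH_y}\chi J_ye^{-itE}\alpha
\]
exist. They extend to isometries of $L^2(K_\pm)$ with $H_yW_\pm=W_\pm E$. Let $\sS(y)=W_+(y)^*W_-(y)$. For smooth compactly supported $\alpha,\alpha'$,
\begin{equation}\label{finite}
\Ag{\sS(y)\alpha,\alpha'}=\lim_{T\to\infty}\big\langle e^{-2iTH_y}\chi J_ye^{iTE}\alpha,\ \chi J_ye^{-iTE}\alpha'\big\rangle,
\end{equation}
locally uniformly in $(n,y)$. When convex domains converge locally to a half-space, the Dirichlet resolvents, and hence the unitary groups, converge strongly. Thus (\ref{finite}) is continuous in $(n,y)$. Since $\sS(y)$ is periodic in $y$, we may define
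\[
\sS_g=\int_{\T^d}e^{-2\pi ig\cdot y}\sS(y)\,dy .
\]
We regard $\tilde\alpha=\alpha/|n\cdot v|^{1/2}$ as a function on $D(n)$. The map $\alpha\mapsto\tilde\alpha$ is unitary.

\begin{lemma}\label{scat}
There are measurable functions $\sigma_g$ on $D(n)$, vanishing unless $\vartheta_g(\xi,\mu)\in D(n)$, such that $\widetilde{\sS_g\alpha}=(\sigma_g\tilde\alpha)\circ\vartheta_g^{-1}$. The functions $P_g=|\sigma_g|^2$ satisfy
\begin{equation}\label{stoch}
\sum_gP_g=1,\qquad\sum_gP_g\circ\vartheta_g^{-1}\le1\qquad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
For $y'\perp n$ we have $\sS(y+y')=e^{iy'\cdot k}\sS(y)e^{-iy'\cdot k}$. Hence $\sS_g$ shifts $\xi$ by $2\pi g^\top$, and it commutes with $E$. This gives the form of $\sS_g$. The second relation in (\ref{stoch}) is Parseval's identity for the contraction $\sS(y)^*$.

For the first relation it suffices to show that $W_-(y)\alpha$ lies in the range of $W_+(y)$ for a.e.\ $y$, when $\alpha\in C_c^\infty(K_-)$. We follow the method of Enss \cite{En}, with a density bound in place of local compactness. Put $u_y(t)=e^{-itH_y}W_-(y)\alpha$. For such families let $\norm{\cdot}_*$ denote the $L^2$ norm in $x$ and in $y\in\T^d$. For $\beta\in C_c^\infty(K)$ write $\beta(D)=J\beta J^*$.

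The operator $H_y$ does not change as $y$ runs through a hyperplane $y_0+n^\perp$. By Plancherel's theorem in the variables $(\xi,\mu)$,
\[
\int_{y_0+n^\perp}\int_\R|u_y(t)\rangle\langle u_y(t)|\,dt\,dy=(2\pi)^dW_-|\tilde\alpha|^2W_-^*\le C\,1_{[0,\mu_0]}(H_{y_0}).
\]
The kernel of the right side is bounded on the diagonal, by the heat kernel estimate. After conjugation by $\beta(D)$ it is bounded there by $C\norm{\beta}_{L^2}^2$. Since $u_{y+\gamma}(x+\gamma)=u_y(x)$ for $\gamma\in\Z^d$, integration over $y\in\T^d$, $x\in\R^d$ is the same as integration over $x\in\T^d$, $y\in\R^d$. It follows that
\begin{equation}\label{dens}
\begin{gathered}
\int_\R\norm{1_{\{0<r<R\}}u(t)}_*^2\,dt\le CR,\\
\int_\R\norm{1_{\{0<r<R\}}\beta(D)u(t)}_*^2\,dt\le CR\norm{\beta}_{L^2}^2 .
\end{gathered}
\end{equation}

Fix $0<\delta<1<M$, and let $T\to\infty$. Let $\zeta$ be a smooth function of $r/T$ with values in $[0,1]$, equal to $1$ on $[2\delta,M]$ and supported in $[\delta,2M]$. Differentiating $\Ag{\min(r/MT,1)u,u}$ in $t$ gives
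\[
\norm{1_{\{r>MT\}}u(t)}_*^2\le C/M+o(1),\qquad 0\le t\le T .
\]
Together with (\ref{dens}), this shows that the mean of $\norm{(1-\zeta)u}_*^2$ over $[0,T]$ is at most $C(\delta+M^{-1})+o(1)$.

Choose $h\in C_c^\infty((0,\mu_0))$ equal to $1$ on $E(\supp\alpha)$. Write $h(E)=\beta_++\beta_-+\beta_0$ with $\beta_\pm\in C_c^\infty(K_\pm)$ and $\norm{\beta_0}_{L^2}^2\le C\delta$. Since $\zeta$ is supported far from the boundary,
\[
\zeta u=\zeta h(H_y)u=\zeta(\beta_++\beta_-+\beta_0)(D)u+o(1).
\]
By (\ref{dens}), the mean of $\norm{\zeta\beta_0(D)u}_*^2$ is at most $CM\delta$. By (\ref{nsp}) and Duhamel's formula,
\[
\norm{[\zeta,\beta_\pm(D)]}\to0,\qquad\norm{(W_\pm J_y^*-1)\beta_\pm(D)\zeta}\to0 .
\]
So $\zeta\beta_+(D)u$ is within $o(1)$ of the range of $W_+$. Taking adjoints, we also get
\[
\zeta\beta_-(D)u(t)=\zeta\beta_-(D)J_ye^{-itE}\alpha+o(1)=o(1),\qquad t\ge0,
\]
because the free incoming packet has moved to $r<0$.

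The distance from $u(t)$ to the range of $W_+$ does not depend on $t$. We have shown that its square is at most $C(\delta+M^{-1}+M\delta)$. Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

We now express $\sigma_g$ through a lifted boundary layer problem. Write a periodic family $u_y(x)$ as a function of $\theta=x\bmod\Z^d$ and of $x-y=x'+rn$, where $x'\perp n$. After a Fourier transform in $x'$, the family $H_y$ becomes the direct integral over $\xi\in n^\perp$ of
\[
\sH_\xi=-\nabla_\xi\cdot A(\theta)\nabla_\xi,\qquad\nabla_\xi=\nabla_\theta+i\xi+n\partial_r .
\]
This operator acts on $\T^d\times\R_+$. It is defined by closing its quadratic form on $C_c^\infty$, so it is self-adjoint and nonnegative.

Fix $g$, put $\xi'=\xi+2\pi g^\top$, and assume $|\xi|,|\xi'|\le r_1$. For an energy $\nu$, let $k=\xi+\kappa_-(\xi,\nu)n$ and $k'=\xi'+\kappa_+(\xi',\nu)n$, and put
\[
\Psi=e^{i(k\cdot n)r}p_k(\theta),\qquad\Psi_g=e^{2\pi ig\cdot\theta}e^{i((k'-2\pi g)\cdot n)r}p_{k'}(\theta).
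\]
These solve $(\sH_\xi-\nu)\Psi=(\sH_\xi-\nu)\Psi_g=0$, with no boundary condition. They are the waves that make up the families $J_y\alpha$ and $e^{2\pi ig\cdot y}J_y\alpha'$. Let $\Psi^\sharp$ be obtained from $\Psi_g$ by replacing $(g,k')$ with $(-g,-k')$. For real $k'$ it equals $\overline{\Psi_g}$. Define
\[
\mathcal T(\xi,\nu,z)=\int_{\T^d\times\R_+}\Big(\chi\Psi-(\sH_\xi-z)^{-1}[\sH_\xi,\chi]\Psi\Big)\,[\sH_{-\xi},\chi]\Psi^\sharp .
\]
The function $\Theta_g(\xi,z)=\mathcal T(\xi,z,z)$ is holomorphic in $\{|z|<\mu_1\}\setminus[0,\infty)$. Put $z_0=-\mu_1/2$.

\begin{lemma}\label{cont}
For a.e.\ $\xi$ with $\Theta_g(\xi,z_0)\ne0$, we have $\sigma_g(\xi,\mu)\ne0$ for a.e.\ $\mu$ such that $(\xi,\mu)$ and $(\xi',\mu)$ both lie in $D(n)$.
\end{lemma}

\begin{proof}
Let $\alpha\in C_c^\infty(K_-)$ and $\alpha'\in C_c^\infty(K_+)$. Put $f(t)=[H,\chi]J_ye^{-itE}\alpha$, and define $f'(t)$ in the same way from $\alpha'$. Duhamel's formula gives
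\begin{gather*}
u_y(t)=\chi J_ye^{-itE}\alpha-i\int_{-\infty}^te^{-i(t-t')H_y}f(t')\,dt',\\
\Ag{\sS(y)\alpha,\alpha'}=-i\int_\R\Ag{u_y(t),f'(t)}\,dt .
\end{gather*}
Both integrals converge absolutely, so we may insert $e^{-\eta(t-t')}$ and let $\eta\downarrow0$ afterwards. Multiply by $e^{-2\pi ig\cdot y}$, integrate over $\T^d$, and apply Plancherel's theorem in $(x',t)$. We obtain
\begin{equation}\label{bv}
i\,|n\cdot v(k)|^{1/2}|n\cdot v(k')|^{1/2}\,\sigma_g(\xi,\mu)=\lim_{\eta\downarrow0}\mathcal T(\xi,\mu,\mu+i\eta)
\end{equation}
in the sense of distributions.

For fixed $\xi$, the function $\mathcal T(\xi,\mu,\mu+i\eta)$ and its derivatives in the second argument are $O(1/\eta)$. Apart from a smooth term, they are matrix elements of the resolvent between vectors depending smoothly on $\mu$. By the spectral theorem they converge as distributions in $\mu$, with bounds locally uniform in $\xi$. Taylor's formula in the second argument then shows that $\Theta_g(\xi,\mu+i\eta)$ has the same limit.

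Thus, for a.e.\ $\xi$, the holomorphic function $\Theta_g(\xi,\cdot)$ has temperate growth, and its boundary value is the locally bounded function on the left of (\ref{bv}). It is therefore locally bounded up to the boundary. By the theorem of F.~and M.~Riesz \cite[Chapter II]{Ga}, its boundary value is nonzero a.e.\ unless it vanishes identically.
\end{proof}

\section{Generic Coefficients}

We prove that two properties are residual in $\cC_\Lambda$. The set $\mathcal G$ in Theorem \ref{thm1} consists of the matrices that have both. In each case we find countably many upper semicontinuous functions of $A$, nonnegative and vanishing on a dense set, whose common zeros have the property.

\begin{proposition}\label{nonzero}
For a residual set of $A$, and for every $g\in\Z^d$, we have $P_g>0$ a.e.\ on $\Sigma\cap\vartheta_g^{-1}\Sigma$.
\end{proposition}

\begin{proof}
Since $z_0<0$, the number $\Theta(A,n,\xi)=\Theta_g(\xi,z_0)$ is defined by a coercive problem. It is measurable in $(n,\xi)$ and analytic in $A$. By Fatou's lemma, the measure of $\{(n,\xi):\Theta=0\}$ is upper semicontinuous in $A$. The Gauss map of $\partial\Omega$ is a diffeomorphism. So, by Lemma \ref{cont}, it suffices to show that this measure vanishes for a dense set of $A$.

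Given $A_0$, consider the matrices in $\cC_\Lambda$ of the form
\[
I+s(A_0-I)+B\sin(2\pi g\cdot x),\qquad s\in\R,\quad B\text{ constant and symmetric}.
\]
They form a convex family of finite dimension. We claim that $\Theta$ does not vanish identically on it if $n$ is irrational. Then, by analyticity and Fubini's theorem, almost every member of the family has the required property.

Let $\sU=\chi\Psi-(\sH_\xi-z_0)^{-1}[\sH_\xi,\chi]\Psi$. This is the solution of $(\sH_\xi-z_0)\sU=0$ which vanishes at $r=0$ and differs from $\Psi$ by a function of finite energy. By Green's formula, $\Theta$ is the Wronskian
\[
\mathcal W(\sU)=\int_{\T^d}n\cdot A\big(\Psi^\sharp\nabla_\xi\sU-\sU\nabla_{-\xi}\Psi^\sharp\big)\,d\theta .
\]
For any solution this quantity is independent of $r$. If $g=0$ and $A=I$, then $\Theta=-2i\kappa_+(\xi,z_0)\ne0$.

If $g\ne0$, choose $b\perp g$ with $b\cdot n\ne0$. The map $x\mapsto x+tb\cos(2\pi g\cdot x)$ preserves volume. It pulls the Laplacian back to an operator with matrix $A_t=I+tB\sin(2\pi g\cdot x)+O(t^2)$. For this operator
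\[
E(k)=k\cdot k,\qquad p_k(\theta)=\exp\big(it\,(k\cdot b)\cos(2\pi g\cdot\theta)\big)
\]
for all $k$. (A different normalization of $p_k$ multiplies $\Theta$ by a nonzero factor.) The decaying solutions $\Psi_0,\Psi_g,\Psi_{-g}$ are thus explicit. At $r=0$,
\begin{gather*}
\Psi-\Psi_0=-2ct\cos(2\pi g\cdot\theta)+O(t^2),\qquad c=i\kappa_+(\xi,z_0)\,b\cdot n\ne0,\\
\Psi_{\pm g}=e^{\pm2\pi ig\cdot\theta}+O(t).
\end{gather*}
The energy estimate gives $\sU=\Psi-\Psi_0+ct(\Psi_g+\Psi_{-g})+O(t^2)$.

The Wronskians of $\Psi$, $\Psi_0$ and $\Psi_{-g}$ are constant multiples of nonconstant exponentials in $r$, since $g\cdot n\ne0$. Hence they vanish. On the other hand $\mathcal W(\Psi_g)=2i\kappa_+(\xi',z_0)+O(t)$. Therefore the derivative of $\Theta$ at $I$ in the direction $B\sin(2\pi g\cdot x)$ is nonzero. This proves the claim.
\end{proof}

For the second property we must be able to deform the surface $\{E=\mu\}$ at finitely many points. This can be done at second order, for every $A$.

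\begin{lemma}\label{second}
Let $0<\mu\le\mu_0$, and let
\[
\ell(f)=\sum_j(c_j+b_j\cdot\nabla)f(k_j)
\]
be a finite sum with real coefficients, where $E(k_j)=\mu$ and $b_j\perp v(k_j)$. Suppose that $\ell$ does not vanish on all even functions. For a real $q\in C^\infty(\T^d)$, write the first Bloch eigenvalue of $H+tq$ as $E+tE_1+t^2E_2+O(t^3)$. Then $q$ can be chosen so that $E_1$ and $\nabla E_1$ vanish at every $k_j$, while $\ell(E_2)\ne0$.
\end{lemma}

\begin{proof}
Let $G_k$ be the kernel of the reduced resolvent of $H$ at $E(k)$, on $k$-quasiperiodic functions. Then $E_1(k)=\int q|p_k|^2$ and
\[
\ell(E_2)=-\iint q(x)q(x')\,\mathcal H(x,x'),\qquad\mathcal H=\ell\big[\operatorname{Re}\overline{\psi_k(x)}G_k(x,x')\psi_k(x')\big].
\]
Suppose the lemma fails. Then this quadratic form vanishes on the orthogonal complement of finitely many smooth functions. Its operator preserves $C^\infty(\T^d)$, so $\mathcal H$ is smooth.

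Fix $x'$, and let $\Gamma$ be a real fundamental solution of $H-\mu$ near $x'$, with pole at $x'$. If $E(k)=\mu$, elliptic regularity shows that $G_k(\cdot,x')-\Gamma$ is smooth near $x'$ and depends smoothly on $k$. The functional $\ell$ involves only the restriction of its argument to $\{E=\mu\}$. Hence $\Gamma\,\mathcal K(\cdot,x')$ is smooth near $x'$, where
\[
\mathcal K(x,x')=\ell\big[\operatorname{Re}\overline{\psi_k(x)}\psi_k(x')\big],\qquad(H-\mu)\mathcal K(\cdot,x')=0 .
\]

Take linear coordinates $w$, centered at $x'$, in which $A(x')=I$. Suppose $\mathcal K(\cdot,x')$ has a first nonzero homogeneous Taylor term $Y$. Then $Y$ is harmonic. The leading term of $\Gamma\mathcal K$ is a nonzero multiple of $|w|^{2-d}Y$, or of $Y\log|w|$ if $d=2$, and it must be a polynomial. This is impossible. For $d=2$ and for odd $d$ that is clear, and for even $d\ge4$ it holds because a nonzero harmonic polynomial is not divisible by $|w|^2$.

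So $\mathcal K(\cdot,x')$ vanishes to infinite order at $x'$, and $\mathcal K\equiv0$ by strong unique continuation \cite{Ar}. Integrating $\mathcal K(x+\gamma,x)$ over $x\in\T^d$ gives $\ell[\cos(k\cdot\gamma)]=0$ for all $\gamma\in\Z^d$. These functions span a dense subspace of the even functions in $C^1(\overline K)$, a contradiction.
\end{proof}

A \emph{recombination} is a pair of distinct broken trajectories on the same time interval, with the same initial point and the same final point in $Z$. The next proof is modeled on the transversality arguments for generic billiards in \cite{PS}, with the coefficients varied in place of the boundary.

\begin{proposition}\label{norec}
Fix $\Omega$. For a residual set of $A$, the points of $Z$ that lie on a trajectory belonging to a recombination form a null set.
\end{proposition}

\begin{proof}
{\bf Step 1: Chains.} A \emph{chain} is a sequence $x_0,k_1,x_1,\dots,k_l,x_l$, with $x_j\in\partial\Omega$ and $E(k_j)=\mu$, such that
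\[
x_j-x_{j-1}=t_jv(k_j),\qquad k_{j+1}=k_j+2\pi g_j+\kappa_jn(x_j),\qquad t_j\ne0,\quad\kappa_j\ne0 .
\]
The $t_j$ may have either sign. The \emph{type} of the chain consists of the $g_j$ and these signs. By strict convexity all the intersections involved are transversal. So a chain of given type depends smoothly on $(x_0,x_1,\mu)$ and on the surface $\{E=\mu\}$. Each step preserves $\varsigma$. We call the chain \emph{closed} if $l\ge2$, $k_l=\pm k_1$, and $k_1,\dots,k_{l-1}$ are distinct up to sign.

In a recombination the two trajectories first separate at a boundary point and finally merge at a boundary point. Follow one of them from the separation to the merger, return backwards along the other, and take the first chord again. This is a chain with a repeated momentum, so it contains a closed chain. Since there are countably many types and the steps preserve null sets, it suffices to prove the following for each type: for a residual set of $A$, the triples $(x_0,x_1,\mu)$ that start a closed chain form a null set.

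If $l=2$, then $k_1$ determines $n(x_1)$ up to countably many choices, and the set is null for every $A$. Let $l\ge3$ and fix an integer $i$. Consider the closed chains of the given type with $\mu\in[1/i,\mu_0]$, for which the chord lengths, the $|\kappa_j|$, and the $|k_a\pm k_b|$ with $a<b<l$ are all at least $1/i$. Let $\mathcal N(A)$ be the set of their initial triples. These sets lie in a fixed compact set, and $A\mapsto\mathcal N(A)$ has closed graph. Hence $|\mathcal N(A)|$ is upper semicontinuous. It remains to show that it vanishes for a dense set of $A$.

{\bf Step 2: Varying $E$.} Fix a point of $\mathcal N(A)$, and let $\omega_j=v(k_j)/|v(k_j)|$. Perturb $E$ by an even function whose value and gradient vanish at $k_1,\dots,k_{l-2}$, and which vanishes at $k_{l-1}$ with a nonzero tangential gradient. Denote first variations by dots.

The chain is unchanged up to $x_{l-2}$. Moreover $\dot k_{l-1}=0$ and $\dot\omega_{l-1}\ne0$. Therefore $\dot x_{l-1}\ne0$, and the normal $n=n(x_{l-1})$ satisfies $\dot n\ne0$. It follows that
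\[
\dot k_l=\dot\kappa_{l-1}n+\kappa_{l-1}\dot n\ne0 .
\]
The perturbation vanishes to second order at $k_l=\pm k_1$, and $\{E=\mu\}$ has positive curvature. Hence $\dot\omega_l\ne0$, whereas $\omega_1$ is fixed.

Consequently some component $\Xi$ of $\omega_l\mp\omega_1$ has a nonzero first variation. The chain depends only on the surface $\{E=\mu\}$ and its tangent planes at the $k_j$. So this variation is a functional $\ell$ as in Lemma \ref{second}.

{\bf Step 3: Varying $A$.} Take $q$ from Lemma \ref{second}. Replacing $E$ by $E+tE_1$ does not change the chain. So, for the operator $H+tq$, we have $\Xi=t^2\ell(E_2)+O(t^3)$ with $\ell(E_2)\ne0$.

The substitution $u=e^{-\beta}w$ turns the equation $-\dv(e^{2\beta}A\nabla u)=\mu u$ into $(H+q_\beta)w=\mu w$, where
\[
q_\beta=-e^{-\beta}He^\beta+\mu(1-e^{-2\beta}).
\]
The differential of $\beta\mapsto q_\beta$ at $0$ is $2\mu-H$. This is invertible on $\T^d$ by the choice of $\mu_0$. Hence $tq=q_{\beta(t)}$ for a curve $\beta(t)=t\beta_1+t^2\beta_2+O(t^3)$, with $\beta_1,\beta_2$ smooth. It follows that, along the family $e^{2(s_1\beta_1+s_2\beta_2)}A$, the function $\Xi$ has a nonzero derivative of order one or two at $s=0$.

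By compactness, finitely many functions $\beta_1,\dots,\beta_N$ serve for all points of $\mathcal N(A)$. Put $A_s=\exp(2\sum s_j\beta_j)A$. Since the graph of $\mathcal N$ is closed, the same nonvanishing holds at every point of $\mathcal N(A_s)$ for small $s$. The zeros of a smooth function at which some derivative is nonzero form a null set. By Fubini's theorem, $|\mathcal N(A_s)|=0$ for almost every small $s$.
\end{proof}

\section{The Limit of the Dirichlet Evolution}

From now on $A\in\mathcal G$. Fix a sequence $L\to\infty$ and a free ultrafilter on it; limits in $L$ are taken along the ultrafilter. Let $Q_L=1_{[0,\mu_0)}(H_L)$. Let $\cM$ be the algebra of bounded sequences $(B_L)$ of operators on the range of $Q_L$, modulo those with $L^{-d}\tr B_L^*B_L\to0$. This tracial ultraproduct is a von Neumann algebra, with the faithful normal finite trace $\tau(B)=\lim L^{-d}\tr B_L$; see \cite[Appendix A]{SS}. We write $\norm B_p=\tau(|B|^p)^{1/p}$. A bounded sequence of operators on $L^2(\R^d)$ defines an element of $\cM$ by compression with $Q_L$.

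By Proposition \ref{calc}, the map $a\mapsto\Op(a)$ extends to a unital embedding of $L^\infty(Z)$ into $\cM$, with $\tau(a)=\int a\,dm$. We identify functions with their images. Multiplication by $F(x/L,x)$ then defines the element $a_F$, and $h(H_L)$ defines $h(E)$, for continuous $F$ and $h$. The unitaries $U_t=(e^{-itLH_L})$ satisfy
\begin{equation}\label{free}
U_taU_t^*=a\circ\Phi_t^{-1}\qquad\text{if }a=0\text{ on }C_t .
\end{equation}

We use the description of such algebras by relations, as in \cite{FM}. Left and right multiplication by $L^\infty(Z)$ commute on $L^2(\cM)$. They define a projection-valued measure $\Pi$ on $Z\times Z$, with $\Pi(B'\times B)w=1_{B'}w1_B$. We say that $w$ is \emph{carried} by $R$ if $\Pi(R)w=w$. The elements of $\cM$ carried by the diagonal form the commutant $\cD$ of $L^\infty(Z)$.

Let $\Phi$ be an injective measure preserving map defined on a subset of $Z$, with graph $\{(\Phi\rho,\rho)\}$. The component $w_\Phi$ of $w\in\cM$ on this graph is the $L^2$ limit of $\sum_i1_{\Phi(B_i)}w1_{B_i}$ along refining partitions. So it belongs to $\cM$, and $w_\Phi b=(b\circ\Phi^{-1})w_\Phi$ for $b\in L^\infty(Z)$. Products and adjoints of such components are carried by the graphs of the composite and inverse maps.

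We regard $P_g$ as a function on $C_t$, through the label of the first reflection. Put
\[
e_t=1-\sum_gP_g1_{Z_{g,t}}\qquad\text{on }C_t .
\]
This is at most the probability that the reflected ray crosses $\Omega$ in time less than $t$. By (\ref{stoch}) and dominated convergence on $\Sigma$,
\begin{equation}\label{short}
\int_{C_t}e_t\,dm=o(t)\qquad\text{as }t\to0 .
\end{equation}

\begin{proposition}\label{one}
Let $X\in\cD$, and let $0\le a\in L^\infty(Z)$ vanish outside $C_t$. Then
\[
\Big|\tau(XU_taU_t^*)-\sum_g\tau\big(X\cdot(P_ga)\circ\Phi_{g,t}^{-1}\big)\Big|\le2\norm X\Big(\int a\,dm\Big)^{1/2}\Big(\int ae_t\,dm\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
All terms are continuous in $a\in L^1$. So we may assume that $a$ is the symbol given by Lemma \ref{frame} for an incoming amplitude $\alpha$ supported in $\{-t<s<0\}$. Represent $X$ by a sequence with $\norm{X_L}\le\norm X$, and put $w_{y,s}=e^{-itLH_L}u_{y,s}[\alpha]$. Then
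\begin{equation}\label{tr}
\tau(XU_taU_t^*)=\lim\iint\Ag{X_Lw_{y,s},w_{y,s}}\,d\sigma\,ds .
\end{equation}

Let $\alpha'$ be an outgoing amplitude as in Lemma \ref{frame}. We claim that, uniformly in $(y,s)$,
\begin{equation}\label{overlap}
\big\langle w_{y,s},u_{y,s+t}[\alpha']\big\rangle=\big\langle\sS(Ly)\alpha(y,s,\cdot),\alpha'(y,s+t,\cdot)\big\rangle+o(1),
\end{equation}
where $\sS$ is taken for the normal $n(y)$. Indeed, measure time in microscopic units from the moment of focusing. By convexity, the rays of the two packets are at distance at least $c|t'|$ from $\partial(L\Omega)$ at time $t'$. By (\ref{nsp}) and Duhamel's formula, the first packet moves freely from time $Ls$ to $-T$, and the second from $T$ to $L(s+t)$, with errors $O(T^{-1})$. For fixed $T$, the remaining evolution converges to that of a half-space. To see this, translate by a lattice vector near $Ly$ and pass to a subsequence along which $n(y)$ and $Ly\bmod\Z^d$ converge. Now (\ref{overlap}) follows from (\ref{finite}).

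Choose finitely many outgoing amplitudes $\alpha_g$ such that the family $\alpha_g(y,s+t,\cdot)$ approximates the family
\begin{equation}\label{target}
1_{\{y+(s+t)v\in\Omega\}}\,\sS_g\alpha(y,s,\cdot),\qquad g\in\Z^d,
\end{equation}
in $\ell^2(L^2)$. We may require them to vanish near the finitely many $y$ at which $n(y)$ is parallel to a difference of two of the chosen indices. Put
\[
w'_{y,s}=\sum_ge^{2\pi iLg\cdot y}u_{y,s+t}[\alpha_g].
\]
The Fourier transform of surface measure on $\partial\Omega$ tends to zero. So $\int F(y,Ly)\,d\sigma\to\iint F\,d\theta\,d\sigma$ for every continuous $F$ on $\partial\Omega\times\T^d$. With (\ref{overlap}), this gives
\[
\lim\iint\norm{w-w'}^2=\iint\Big(\norm\alpha^2+\sum_g\norm{\alpha_g}^2-2\operatorname{Re}\sum_g\Ag{\sS_g\alpha,\alpha_g}\Big).
\]
As the $\alpha_g$ approach (\ref{target}), the right side tends to $\int ae_t\,dm$, by Lemma \ref{scat}. In the same limit, $\iint\norm w^2$ and $\iint\norm{w'}^2$ are at most $\int a\,dm$. Thus replacing $w$ by $w'$ in (\ref{tr}) changes it by at most the right side of the asserted inequality.

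Now expand $\iint\Ag{X_Lw',w'}$. By Lemma \ref{frame}, the term with index $(g,g)$ converges to $\tau(Xa_g)$, where $a_g$ is the symbol of $\alpha_g$. As the approximation improves, $a_g$ tends to $(P_ga)\circ\Phi_{g,t}^{-1}$ in $\ell^1(L^1)$.

A term with index $(g,g')$, $g\ne g'$, converges to $\tau(XY)$, where
\[
Y=L^d\iint e^{2\pi iL(g-g')\cdot y}\big|u_{y,s}[\alpha_g]\big\rangle\big\langle u_{y,s}[\alpha_{g'}]\big|\,d\sigma\,ds .
\]
This operator is bounded, by Lemma \ref{frame} and the Cauchy--Schwarz inequality. Split both amplitudes by a fine partition of unity in $k$. If two pieces have disjoint supports in $k$, then $Y=\beta Y\beta'$ in $\cM$ for functions with $\beta\beta'=0$. Since $X\in\cD$, we get $\tau(XY)=0$. Otherwise $|k-k'|$ is small on their supports, and the phase $y\cdot(2\pi(g-g')-k+k')$ has no stationary point in $y$. Then $Y=0$ in $\cM$. This completes the proof.
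\end{proof}

\begin{proposition}\label{support}
For $T>0$, the element $U_T$ is carried by the set of pairs $(\rho',\rho)$ such that a broken trajectory of duration $T$ leads from $\rho$ to $\rho'$.
\end{proposition}

\begin{proof}
Consider the measure $\nu_t(R)=\norm{\Pi(R)U_t1_{C_t}}_2^2$. Let $\nu_t'$ be the sum over $g$ of the measures $P_g\,dm$, transported to the graphs of the $\Phi_{g,t}$. Let $(B_i)$ be a finite partition of $C_t$, and let $|b_i|\le1$. Apply Proposition \ref{one} with $a=1_{B_i}$ and $X=b_i$, and sum over $i$. By the Cauchy--Schwarz inequality and (\ref{short}),
\[
\Big|(\nu_t-\nu_t')\Big(\sum_ib_i\otimes1_{B_i}\Big)\Big|\le2m(C_t)^{1/2}\Big(\int e_t\,dm\Big)^{1/2}=o(t).
\]
So $\nu_t-\nu'_t$ has total variation $o(t)$.

By (\ref{free}), $U_t1_{Z\setminus C_t}$ is carried by the graph of $\Phi_t$. Let $Y=\sum_iw_i$ be the sum of this component of $U_t$ and of its components on the graphs of finitely many $\Phi_{g,t}$. Taking enough of them, we have
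\[
U_t-Y=(U_t-Y)1_{C_t},\qquad\norm{U_t-Y}_2^2=o(t).
\]

Each $w_iw_i^*$ lies in $\cD$. Left multiplication by $\cD$ commutes with $\Pi$, and the graphs are disjoint up to null sets. So, for $0\le X\in\cD$,
\[
\sum_i\tau(Xw_iw_i^*)=\sum_i\norm{X^{1/2}w_i}_2^2\le\norm{X^{1/2}U_t}_2^2=\tau(X).
\]
Hence $\sum_iw_iw_i^*\le1$. By induction $\sum ww^*\le1$, where $w$ runs through the words of length $j$ in the $w_i$. By Proposition \ref{norec}, distinct words are carried by graphs that are disjoint up to null sets. They are therefore orthogonal, and for every measurable $B\subset Z$,
\[
\norm{1_BY^j}_2^2=\sum_w\tau(1_Bww^*)\le m(B).
\]

Now take $t=T/N$. Telescoping gives
\[
\norm{U_T-Y^N}_1\le\sum_{j<N}\norm{U_t-Y}_2\,\norm{1_{C_t}Y^j}_2=N\,o(t^{1/2})\,O(t^{1/2})\to0
\]
as $N\to\infty$. Since $Y^N$ is bounded in $L^2(\cM)$, it converges to $U_T$ weakly in $L^2(\cM)$. Each $Y^N$ is carried by the set in the statement, and hence so is $U_T$.
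\end{proof}

\section{Equidistribution of Dirichlet Eigenfunctions}

\begin{proposition}\label{erg}
Let $a\in L^\infty(Z)$ be real, with $\bar a=0$. Then $0$ belongs to the closed convex hull of $\{U_taU_t^*:t\in\R\}$ in $L^2(\cM)$.
\end{proposition}

\begin{proof}
{\bf Step 1: The time average lies in $\cD$.} By (\ref{free}), the map $t\mapsto U_taU_t^*$ is continuous in $L^2(\cM)$. By von Neumann's ergodic theorem, its averages over $[0,T]$ and over $[-T,0]$ converge to the same element $X$. This element is self-adjoint and bounded, it commutes with every $U_t$, and $\norm X_2^2=\tau(Xa)$. We must show that $X=0$.

Let $R_-$ be the set of pairs that are the final points of two broken trajectories with the same duration and the same initial point. Let $R_+$ be the set of pairs that are the initial points of two broken trajectories with the same duration and the same final point. Trajectories can be prolonged slightly, so the durations may be taken rational. Thus $R_\pm$ are countable unions of graphs.

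By Proposition \ref{support}, $U_t$ is an $L^2$ limit of finite sums of its components along broken trajectories. Approximating first one factor and then the other, we see that $U_taU_t^*$ is carried by $R_-$ for $t>0$, and by $R_+$ for $t<0$. Hence $X$ is carried by $R_-\cap R_+$. A pair of distinct points in this intersection yields a recombination through them. By Proposition \ref{norec}, $X$ is carried by the diagonal. That is, $X\in\cD$.

{\bf Step 2: The boundary relation.} Define $f\in L^\infty(Z)$ by $\tau(Xb)=\int fb\,dm$ for all $b\in L^\infty(Z)$. By (\ref{free}), $f$ is constant along chords. It therefore defines two functions on $\Sigma$: the value $f_-$ on the incoming chord and the value $f_+$ on the outgoing chord. They have the same norm in $L^2(\varsigma)$.

Let $b\ge0$ be a bounded function on $\Sigma$, regarded as a function on $C_t$. Since $X$ commutes with $U_t$, we have $\tau(XU_tbU_t^*)=\tau(Xb)$. Apply Proposition \ref{one}, divide by $t$, and let $t\to0$. By (\ref{short}) the error disappears. As $b$ is arbitrary,
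\[
f_-=\sum_gP_g\cdot(f_+\circ\vartheta_g)\qquad\text{a.e.\ on }\Sigma .
\]
Together with (\ref{stoch}), this gives
\[
\sum_g\int P_g\,|f_+\circ\vartheta_g-f_-|^2\,d\varsigma\le\norm{f_+}_{L^2}^2-\norm{f_-}_{L^2}^2=0 .
\]
By Proposition \ref{nonzero}, $f_+\circ\vartheta_g=f_-$ a.e.\ on $\Sigma\cap\vartheta_g^{-1}\Sigma$, for every $g$.

{\bf Step 3: Ergodicity.} The case $g=0$ gives $f_+=f_-$. For a.e.\ $(y,\mu)$, this function of $\xi$ is defined on an open convex set. It is invariant there under the translations $2\pi g^\top$, which are dense. Mollifying, we find that it is constant. Thus $f_\pm=h(y,\mu)$ for some function $h$.

Since $f$ is constant along chords, $h(y,\mu)=h(y',\mu)$ for a.e.\ pair of boundary points. So $f$ is a function of $E$ alone. Finally $\norm X_2^2=\int fa\,dm=0$, because $\bar a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $a$ is real. If the theorem fails, the sum stays above a positive constant along some sequence $L\to\infty$. Form $\cM$ along this sequence. The function $\bar a$ is continuous on $[0,\mu_0]$, and the sequence
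\[
B_L=Q_L\big(B-\bar a(H_L)\big)Q_L
\]
defines the element $a_0=a-\bar a(E)$, which satisfies $\bar a_0=0$.

Conjugation by $e^{-itLH_L}$ does not change the diagonal entries $\Ag{B_L\varphi_j,\varphi_j}$. The sum of their squares is at most the square of the Hilbert--Schmidt norm. So, for every finite convex combination,
\[
\lim L^{-d}\sum_{j\in I_\e(\mu_0)}|\Ag{B_L\varphi_j,\varphi_j}|^2\le\Big\|\sum_ic_iU_{t_i}a_0U_{t_i}^*\Big\|_2^2 .
\]
By Proposition \ref{erg} the right side can be made arbitrarily small. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor}]
If $F=F(x)$, then $a_F=F$, and $\bar a_F$ is the mean of $F$ over $\Omega$. By Proposition \ref{calc}(iv), $\#I_\e(\mu)\ge c_\mu\e^{-d}$ for small $\e$. So Theorem \ref{thm1} follows from Theorem \ref{thm2}.

For the corollary, apply Theorem \ref{thm1} to a sequence of values of $\mu$ tending to zero and to a countable dense set of $F$. A diagonal argument gives $\mu_\e\to0$ for which (\ref{qe}) holds. By the min-max principle $\lambda_{0,j}\le\Lambda^2\lambda_{\e,j}$. Hence (\ref{kls}) gives $|\lambda_{\e,j}/\lambda_{0,j}-1|\le C\mu_\e^{1/2}$ for $j\in I_\e(\mu_\e)$.
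\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} G.~Allaire and C.~Conca, \emph{Bloch wave homogenization and spectral asymptotic analysis}, J. Math. Pures Appl. \textbf{77} (1998), 153--208.

\bibitem{AKMP} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat and C.~Prange, \emph{Quantitative analysis of boundary layers in periodic homogenization}, Arch. Ration. Mech. Anal. \textbf{226} (2017), 695--741.

\bibitem{Ar} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{CZ} C.~Castro and E.~Zuazua, \emph{Low frequency asymptotic analysis of a string with rapidly oscillating density}, SIAM J. Appl. Math. \textbf{60} (2000), 1205--1233.

\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. \textbf{102} (1985), 497--502.

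\bibitem{CV} C.~Conca and M.~Vanninathan, \emph{Homogenization of periodic structures via Bloch decomposition}, SIAM J. Appl. Math. \textbf{57} (1997), 1639--1659.

\bibitem{En} V.~Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering. I}, Comm. Math. Phys. \textbf{61} (1978), 285--291.

\bibitem{FM} J.~Feldman and C.~C.~Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 325--359.

\bibitem{Ga} J.~B.~Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GL} P.~G\'erard and \'E.~Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. \textbf{71} (1993), 559--607.

\bibitem{GMMP} P.~G\'erard, P.~A.~Markowich, N.~J.~Mauser and F.~Poupaud, \emph{Homogenization limits and Wigner transforms}, Comm. Pure Appl. Math. \textbf{50} (1997), 323--379.

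\bibitem{GM} D.~G\'erard-Varet and N.~Masmoudi, \emph{Homogenization and boundary layers}, Acta Math. \textbf{209} (2012), 133--178.

\bibitem{JSS} D.~Jakobson, Y.~Safarov and A.~Strohmaier, \emph{The semiclassical theory of discontinuous systems and ray-splitting billiards}, with an appendix by Y.~Colin de Verdi\`ere, Amer. J. Math. \textbf{137} (2015), 859--906.

\bibitem{KLS} C.~Kenig, F.~Lin and Z.~Shen, \emph{Estimates of eigenvalues and eigenfunctions in periodic homogenization}, J. Eur. Math. Soc. \textbf{15} (2013), 1901--1925.

\bibitem{Ke} S.~Kesavan, \emph{Homogenization of elliptic eigenvalue problems. I, II}, Appl. Math. Optim. \textbf{5} (1979), 153--167 and 197--216.

\bibitem{Ku} P.~Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem{La} V.~F.~Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR-Izv. \textbf{7} (1973), 185--214.

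\bibitem{LS} F.~Lin and Z.~Shen, \emph{Uniform boundary controllability and homogenization of wave equations}, arXiv:1904.12172.

\bibitem{MS} T.~McKenzie and M.~Sabri, \emph{Quantum ergodicity for periodic graphs}, Comm. Math. Phys. \textbf{403} (2023), 1477--1509.

\bibitem{MV} S.~Moskow and M.~Vogelius, \emph{First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 1263--1299.

\bibitem{PS} V.~Petkov and L.~Stoyanov, \emph{Geometry of reflecting rays and inverse spectral problems}, Wiley, 1992.

\bibitem{Pr} C.~Prange, \emph{First-order expansion for the Dirichlet eigenvalues of an elliptic system with oscillating coefficients}, Asymptot. Anal. \textbf{83} (2013), 207--235.

\bibitem{SV} F.~Santosa and M.~Vogelius, \emph{First-order corrections to the homogenized eigenvalues of a periodic composite medium}, SIAM J. Appl. Math. \textbf{53} (1993), 1636--1668.

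\bibitem{SZ} Z.~Shen and J.~Zhuge, \emph{Boundary layers in periodic homogenization of Neumann problems}, Comm. Pure Appl. Math. \textbf{71} (2018), 2163--2219.

\bibitem{Sh} A.~I.~Shnirelman, \emph{Ergodic properties of eigenfunctions}, Uspekhi Mat. Nauk \textbf{29} (1974), no.~6, 181--182.

\bibitem{Shu} M.~A.~Shubin, \emph{The spectral theory and the index of elliptic operators with almost periodic coefficients}, Russian Math. Surveys \textbf{34} (1979), no.~2, 109--157.

\bibitem{SS} A.~M.~Sinclair and R.~R.~Smith, \emph{Finite von Neumann algebras and masas}, Cambridge University Press, 2008.

\bibitem{Ze} S.~Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. \textbf{55} (1987), 919--941.

\bibitem{ZZ} S.~Zelditch and M.~Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. \textbf{175} (1996), 673--682.

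\bibitem{Zh} J.~Zhuge, \emph{First-order expansions for eigenvalues and eigenfunctions in periodic homogenization}, arXiv:1804.10739.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
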